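# A canonical integral of Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is exactly one way to average norms on finite-dimensional complex vector spaces that respects bilinear maps and duality and is unchanged when the average is adjoined to the data. It extends uniquely to an integral of families of norms over a probability space. In dimension one this is the Lebesgue integral, for two norms it is Calderón's complex interpolation, and for Hilbert norms it is the Karcher mean. In general it is a new interpolation method, which is invariant under rearrangement and satisfies the duality theorem. We construct it for spaces of any dimension and characterize it there as an initial object. Over the real numbers, no such average exists.

## 1. Introduction

Leinster [16] showed that $L^p[0,1]$ and the Lebesgue integral are determined by a universal property. He proposed such characterizations as a way of finding theories of integration in settings where the right definition is unknown. This paper carries out that proposal one categorical level higher: the values of the integrand are normed spaces rather than numbers.

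Two norms have a well-established weighted mean, given by Calderón's complex interpolation [7]. For three or more norms there are many candidates. Calderón's construction can be iterated, but the result depends on the order. The method of Coifman, Cwikel, Rochberg, Sagher and Weiss [8] places the spaces around the boundary of a disc. It commutes with duality, but depends on how the spaces are arranged [11, 18]. The method of Favini and Lions [12] is symmetric, but does not commute with duality. We show that three simple axioms single out one symmetric method.

A **mean** is a rule $F$ that assigns to each nonempty list $N_1,\dots,N_m$ of norms on a finite-dimensional complex vector space a norm $F(N_1,\dots,N_m)$ on that space. It must be independent of the order of the list and satisfy:

- **(I)** a linear or bilinear map that is a contraction for the $i$th norms, for every $i$, is a contraction for their means;
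- **(II)** $F(N_1^*,\dots,N_m^*)=F(N_1,\dots,N_m)^*$, where $*$ denotes the dual norm;
- **(III)** if $N=F(N_1,\dots,N_m)$ then $F(N_1,\dots,N_m,N)=N$.

**Theorem A.** *There is exactly one mean.*

Now replace lists by families. A **family** of norms on a complex vector space $V$, indexed by a probability space $X$, consists of norms $N_x$ ($x\in X$), all bounded below by a single norm, such that $x\mapsto N_x(v)$ is bounded and measurable for each $v$.

An **integral** assigns a norm $\int_X N$ to each family on a finite-dimensional space. It must be unchanged when the family is pulled back along a measure-preserving map, satisfy (I) and (II) with $x$ in place of $i$, and satisfy (III) in the following form. If $X=Y\sqcup Z$, where $Y$ has positive measure, and $N_z=\int_YN$ for all $z\in Z$, then $\int_XN=\int_YN$. Here the measure on $Y$ is normalized.

**Theorem B.** *There is exactly one integral.*

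These theorems have three consequences.

First, they give a canonical interpolation method for any number of spaces. The Riesz–Thorin theorem and the duality theorem hold for it with constant $1$, and it involves no auxiliary choice of domain or ordering.

Second, they derive several classical constructions from axioms that mention no holomorphic function, inner product or exponent. On $\mathbb C$, the integral of the norms $e^{u(x)}|\cdot|$ is $e^{\int u}|\cdot|$. Two norms give Calderón's method, and Hilbert norms give the Karcher mean. The $p$-norms, which are an input to Leinster's theorem, arise as the integrals of the $1$-norm and the $\infty$-norm (Examples 4.1).

Third, they show that complex scalars are essential. Over $\mathbb R$, axioms (I) and (II) are already inconsistent (Proposition 4.3).

We now describe the proofs. Section 2 constructs the integral by an explicit formula, in terms of holomorphic martingales of a Poisson process. The formula applies in any dimension, so it also integrates families of Banach spaces (Theorem 2.3).

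Section 3 proves uniqueness. Axioms (I) and (II) force any mean to obey a Jensen inequality for holomorphic functions. Axiom (III) allows us to dilute a list with many copies of its mean, and in the limit the original entries cease to interact. This leads to a version of the Karcher equation for arbitrary norms, which has exactly one solution (Corollary 3.7).

Section 4 gives examples and treats infinite dimensions. There the integral is the initial extension of the finite-dimensional theory, and it is the only extension under a mild approximation hypothesis (Theorem 4.5). The dual of the integral is always given by an explicit formula. We do not know whether it equals the integral of the duals without an approximation hypothesis.

**Related work.** For Hilbert norms, the problem of averaging more than two goes back to Ando, Li and Mathias [1]. The Karcher mean was studied by Bhatia and Holbrook [6] and by Lawson and Lim [15]. Its approximation by two-variable means, due to Holbrook [13] and to Lim and Pálfia [17], is the model for Lemma 3.4. Roy [19] recently showed that the matrix means respecting order, unitary conjugation, direct sums and tensor products are the limits of interpolation on the disc. These results concern Hilbert norms only. Berndtsson, Cordero-Erausquin, Klartag and Rubinstein [5] study duality for interpolation of real norms.

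Our construction adapts Varopoulos's holomorphic martingales [21] from Brownian motion to a Poisson process. Lemma 3.2 combines Bishop's construction of Jensen measures with an argument in the spirit of Janson's description of the complex method by Fourier series [22]. Lemma 3.5 is a penalization of the kind used for viscosity solutions. Proposition 4.3 uses tensor powers as in Aubrun and Nechita [3].

**Conventions.** Vector spaces are complex unless stated otherwise. Measure spaces are standard Borel, with finite nonzero total measure. For norms on a finite-dimensional space, put
$$d(N,N')=\max_{v\neq0}|\log N(v)-\log N'(v)|.$$
Closed balls for this metric are compact.

## 2. Construction of the integral

Fix a measure space $(X,\mu)$. Let $\Pi$ be a Poisson process on $(0,\infty)\times X\times\mathbb R$ with intensity $dt\,d\mu(x)\,dy$. Let $(\mathcal F_t)$ be its completed filtration, and let $L^2$ be the space of square-integrable complex random variables determined by $\Pi$. For $f\in L^2$, write $f_t$ for the right-continuous martingale $\mathbb E(f\mid\mathcal F_t)$. We use three standard facts [2, 14].

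- **(P1)** The compensated stochastic integral $J$ is an isometry from the square-integrable predictable functions $\phi(t,x,y)$ onto the elements of $L^2$ of expectation zero. If $f=\mathbb Ef+J(\phi)$, we call $\phi$ the **integrand** of $f$. The martingale $f_t$ jumps by $\phi(t,x,y)$ at each point $(t,x,y)$ of $\Pi$.
- **(P2)** A predictable set that almost surely contains no point of $\Pi$ is null. So the integrand is determined by the jumps. Also, if $f$ takes values in a closed convex set, then so does $f_{t-}+\phi(t,x,y)$, almost everywhere.
- **(P3)** (Itô's formula.) Let $f$ be $\mathbb C^n$-valued. Let $\Psi$ be entire, with second derivatives bounded on a closed convex set containing the values of $f$. Then $\Psi(f_t)$ is a local martingale plus the integral up to time $t$, against the intensity, of $\Psi(f_-+\phi)-\Psi(f_-)-\Psi'(f_-)\phi$.

Let $H^2\subset L^2(\mathbb R)$ be the Hardy space of the upper half-plane. Then $L^2(\mathbb R)=H^2\oplus\overline{H^2}$, and a product of two functions in $H^2$ has integral zero. Define
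$$\mathcal H_0=\{J(\phi):\phi(t,x,\cdot)\in H^2\text{ almost everywhere}\},\qquad\mathcal H=\mathbb C\oplus\mathcal H_0.$$
By (P1), there is an orthogonal decomposition $L^2=\mathbb C\oplus\mathcal H_0\oplus\overline{\mathcal H_0}$. Hence
$$\mathcal H=\{f\in L^2:\mathbb E(fg)=0\text{ for all }g\in\mathcal H_0\},\tag{1}$$
and $\mathbb E(fg)=\mathbb Ef\,\mathbb Eg$ for all $f,g\in\mathcal H$.

**Lemma 2.1.**

1. *If $f,g\in\mathcal H$ and $g$ is bounded, then $fg\in\mathcal H$.*
2. *If $u\in L^2$ is real and bounded above, there is $h\in\mathcal H$ with $|h|=e^u$ and $\mathbb Eh=e^{\mathbb Eu}$.*

*Proof.* For (1), let $\phi$ and $\psi$ be the integrands of $f$ and $g$. The correction term in (P3) is the integral of $\phi\psi$, which vanishes on integrating over $y$. So $f_tg_t$ is a local martingale. It is dominated by $\|g\|_\infty\sup_t|f_t|\in L^2$, so it is the martingale of $fg$. Its jumps show that the integrand of $fg$ is $f_-\psi+g_-\phi+\phi\psi$. This lies in $H^2$ as a function of $y$, since $\psi$ is bounded by (P2).

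For (2), write $u=\mathbb Eu+a+\bar a$ with $a\in\mathcal H_0$. Put $w=\mathbb Eu+2a$, so that $\operatorname{Re}w=u$, and let $\phi$ be the integrand of $w$. By (P2), for almost every sample point and $(t,x)$, the function $\operatorname{Re}\phi(t,x,\cdot)$ is bounded above on $\mathbb R$, and therefore on the half-plane. Hence $e^\phi-1\in H^2$, and $e^\phi-1-\phi$ is a product of two functions in $H^2$. By (P3), $e^{w_t}$ is a bounded martingale, and its integrand is $e^{w_-}(e^\phi-1)$. Take $h=e^w$. ∎

Let $(\tau,\mathbf x,\mathbf y)$ be the earliest point of $\Pi$ whose last coordinate lies in $[0,1]$. We call $\mathbf x$ the **label** of $\Pi$. Its distribution is $\mu/\mu(X)$.

Given a family of norms on a vector space $V$ of any dimension, define
$$\bar N(v)=\Bigl(\int_XN\Bigr)(v)=\inf\bigl\{\operatorname{ess\,sup}N_{\mathbf x}(f):f\in\mathcal H\otimes V,\ \mathbb Ef=v\bigr\}.\tag{2}$$
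The tensor product is algebraic. Formula (2) defines a norm, since by Jensen's inequality it dominates any norm lying below all the $N_x$. Multiplying $\mu$ by a constant merely rescales time, and so does not affect $\bar N$.

For a finite-dimensional subspace $E\subset V$, write $\bar N^E$ for the integral of the restricted family. Then $\bar N^E(v)$ decreases as $E$ increases, and
$$\bar N(v)=\inf_{E\ni v}\bar N^E(v).\tag{3}$$

**Lemma 2.2.** *For every $f\in\mathcal H\otimes V$,*
$$\bar N(\mathbb Ef)\le\exp\mathbb E\log N_{\mathbf x}(f)\le\mathbb EN_{\mathbf x}(f).$$

*Proof.* Take $h$ as in Lemma 2.1, with $u=-\log(\varepsilon+N_{\mathbf x}(f))$. Then $hf/\mathbb Eh$ belongs to $\mathcal H\otimes V$, has expectation $\mathbb Ef$, and has $N_{\mathbf x}$-norm at most $e^{-\mathbb Eu}$. Let $\varepsilon\to0$. ∎

**Theorem 2.3 (Properties of the integral).** *The following hold in any dimension.*

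**(a)** *Let $T$ be a multilinear map and $u$ an integrable real function on $X$ such that*
$$N_x(T(v^1,\dots,v^n))\le e^{u(x)}\prod_lN^l_x(v^l)$$
*for all $x$ and all vectors $v^l$. Then*
$$\bar N(T(v^1,\dots,v^n))\le e^{\mathbb Eu(\mathbf x)}\prod_l\overline{N^l}(v^l).$$

**(b)** *A linear functional $\xi$ satisfies $\bar N^*(\xi)\le c$ if and only if there is a linear map $G\colon V\to\mathcal H$ such that, for each $v$, we have $\mathbb E(Gv)=\xi(v)$ and $|Gv|\le cN_{\mathbf x}(v)$ almost surely. In particular, if $\dim V<\infty$ then $(\int_XN)^*=\int_XN^*$.*

**(c)** *The integral is unchanged by pullback along measure-preserving maps.*

**(d)** *If $X=Y\sqcup Z$ and $N_z=\int_YN$ for all $z\in Z$, then $\int_XN=\int_YN$.*

*Proof.* (a) Choose bounded $f^l$ that nearly attain the infimum (2) for $v^l$. By Lemma 2.1, $T(f^1,\dots,f^n)$ lies in $\mathcal H\otimes V$, and its expectation is $T(v^1,\dots,v^n)$. Apply Lemma 2.2.

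(b) Suppose that $G$ exists, and let $f=\sum a_j\otimes v_j\in\mathcal H\otimes V$. The bound on $G$ holds almost surely on the whole span of the $v_j$ at once. So
$$|\xi(\mathbb Ef)|=\Bigl|\mathbb E\sum a_j\,Gv_j\Bigr|\le c\,\mathbb EN_{\mathbf x}(f),$$
giving $\bar N^*(\xi)\le c$.

Conversely, suppose that $\bar N^*(\xi)\le c$. By Lemma 2.2, the functional $f\mapsto\xi(\mathbb Ef)$ on $\mathcal H\otimes V$ is bounded by $c\,\mathbb EN_{\mathbf x}(f)$. Extend it to a functional $\Lambda$ on $L^2\otimes V$ with the same bound. For each $v$ there is a unique random variable $Gv$ with $\Lambda(a\otimes v)=\mathbb E(a\,Gv)$ for all $a$, and $|Gv|\le cN_{\mathbf x}(v)$. Taking $a\in\mathcal H_0$ and using (1) gives $Gv\in\mathcal H$. Taking $a=1$ gives $\mathbb E(Gv)=\xi(v)$.

If $\dim V<\infty$, then $G$ is an element of $\mathcal H\otimes V^*$, and the condition on it is the one in (2) for the dual family.

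(c) A measure-preserving map $X\to Y$ sends the Poisson process of $X$ to that of $Y$. It preserves labels and induces an inclusion $\mathcal H_Y\subset\mathcal H_X$. So pullback cannot increase the integral. Applying this to the dual family gives equality in finite dimensions, and (3) gives it in general.

(d) We may assume that $\mu(Z)>0$. The process $\Pi$ is the union of independent processes $\Pi_Y$ and $\Pi_Z$. Write $\tau_Y,\tau_Z$ for the corresponding times, $\mathbf x_Y$ for the label of $\Pi_Y$, and $M=\int_YN$. Let $f\in\mathcal H_Y\otimes V$ with $\mathbb Ef=v$ and $N_{\mathbf x_Y}(f)\le c$. We claim that for each $t$, almost surely,
$$N_{\mathbf x_Y}(f_t)\le c\ \text{ on }\{\tau_Y\le t\},\qquad M(f_t)\le c\ \text{ on }\{\tau_Y>t\}.\tag{4}$$
The first inequality is Jensen's.

For the second, condition on $\Pi_Y$ up to time $t$, and regard $f$ as a function of the later points, shifted back by $t$. Let $g\in(\mathcal H_Y)_0$ be evaluated on the shifted process, and let $a$ be bounded and $\mathcal F_t$-measurable. Then $ag\in(\mathcal H_Y)_0$, so $\mathbb E(fg\mid\mathcal F_t)=0$. By (1) and separability, $f$ is almost surely an element of $\mathcal H_Y\otimes V$ as a function of the shifted process. Its conditional expectation is $f_t$. On $\{\tau_Y>t\}$, the label of the shifted process is $\mathbf x_Y$. This proves (4).

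The stopped variable $f_{\tau_Z}$ lies in $\mathcal H_X\otimes V$ and has expectation $v$. Since $\tau_Z$ is independent of $\Pi_Y$, (4) gives $N_{\mathbf x}(f_{\tau_Z})\le c$. Hence $\int_XN\le M$. In finite dimensions, duality gives equality.

In general, fix a finite-dimensional subspace $E$ and $\varepsilon>0$. By (3) and Dini's theorem, there is a finite-dimensional $E'\supset E$ such that the integral $M'$ of $(N_y|_{E'})_{y\in Y}$ satisfies $M\le M'\le e^\varepsilon M$ on $E$. Replace $M$ by $M'$ on $Z$. On $E$, this multiplies the integral over $X$ by at most $e^\varepsilon$. The new integral computed in $E$ dominates the one computed in $E'$, which is $M'$ by the finite-dimensional case. So $\bar N^E\ge e^{-\varepsilon}M$, and (3) finishes the proof. ∎

Theorem 2.3 gives the existence statement in Theorem B. Restricting to uniform measures on finite sets gives the existence statement in Theorem A.

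## 3. Uniqueness of the integral

In this section all vector spaces are finite-dimensional, and $F$ is a symmetric rule satisfying (I) and (II). Axiom (III) is not used until Proposition 3.6. We abbreviate $F(N_1,\dots,N_m)$ to $F(N)$.

**Lemma 3.1.** *For $w_1,\dots,w_m>0$,*
$$F(w_1N_1,\dots,w_mN_m)=(w_1\cdots w_m)^{1/m}F(N).$$
*The norm of a linear or bilinear map for the means is at most the geometric mean of its $m$ given norms. Also, $F(N,\dots,N)=N$.*

*Proof.* On $\mathbb C$, write $F(w_1|\cdot|,\dots,w_m|\cdot|)=\varphi(w)|\cdot|$. Axiom (I) for multiplication gives $\varphi(ww')\le\varphi(w)\varphi(w')$, and (II) gives $\varphi(w^{-1})=\varphi(w)^{-1}$. So $\varphi$ is a homomorphism. It is symmetric, and (I) for scalar maps gives $\varphi(cw)=c\varphi(w)$. Multiplying the cyclic shifts of $w$ gives $\varphi(w)^m=\prod w_i$.

Axiom (I) for $\mathbb C\times V\to V$ now gives $F(wN)\le\varphi(w)F(N)$. Replacing $w$ by $w^{-1}$ gives equality. The statement on maps follows by rescaling. Applied to $\lambda\mapsto\lambda v$, it gives $F(N,\dots,N)\le N$, and (II) gives equality. ∎

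Next we extract holomorphic functions from the axioms. Fix $m\ge2$, and put
$$s=1/m,\qquad z^0=(s,\dots,s),\qquad K_j=\{z\in\mathbb C^m:\operatorname{Re}z=e_j\},\qquad K=\bigsqcup_jK_j,$$
where $e_j$ is the $j$th basis vector. Write $j(z)=j$ for $z\in K_j$. An **exponential polynomial** is a finite sum $g(z)=\sum_\lambda e^{\langle\lambda,z\rangle}v_\lambda$ with $\lambda\in\mathbb R^m$.

**Lemma 3.2 (Jensen inequality).** *There is a permutation-invariant probability measure $\rho$ on $K$ such that*
$$\log F(N)(g(z^0))\le\int\log N_{j(z)}(g(z))\,d\rho(z)\tag{5}$$
*for all norms $N_1,\dots,N_m$ on any space $V$ and all $V$-valued exponential polynomials $g$. Under $\rho$, each coordinate is distributed according to the harmonic measure $\omega_s$ of the strip $0\le\operatorname{Re}z\le1$ at the point $s$.*

*Proof.* We first prove that
$$F(N)(g(z^0))\le\sup_{z\in K}N_{j(z)}(g(z)).\tag{6}$$
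For a finite set $\Lambda\subset\mathbb R^m$, let $E_\Lambda$ be the space of scalar exponential polynomials with frequencies in $\Lambda$. Give it the $m$ norms $\sup_{K_j}|a|$, and let $\|\cdot\|_\Lambda$ be their mean.

The functional taking the coefficient of $e^{\langle\lambda,z\rangle}$ has $j$th norm at most $e^{-\lambda_j}$. By Lemma 3.1, its norm for the mean is at most $e^{-\langle\lambda,z^0\rangle}$. Hence $|a(z^0)|\le|\Lambda|\,\|a\|_\Lambda$. Apply this to $a^r$, whose frequencies lie in a set of size at most $(r+1)^{|\Lambda|}$. By (I) for multiplication,
$$|a(z^0)|^r\le(r+1)^{|\Lambda|}\|a\|_\Lambda^r.$$
So $|a(z^0)|\le\|a\|_\Lambda$.

If the right-hand side of (6) is at most $1$, then the map $V^*\to E_\Lambda$, $\xi\mapsto\xi\circ g$, is a contraction for each $j$. Therefore $|\xi(g(z^0))|\le F(N^*)(\xi)=F(N)^*(\xi)$ for all $\xi$. This proves (6).

Now give $V\otimes W$ the projective tensor norms $N_j\otimes N'_j$. The evaluation map $V^*\times(V\otimes W)\to W$ is a contraction for each $j$. By (I) and (II),
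$$F(N\otimes N')(v\otimes w)\ge F(N)(v)\,F(N')(w).\tag{7}$$
Consider all functions on $K$ of the form
$$u(z)=\log\bigl(\varepsilon+N_{j(z)}(g(z))\bigr)-\log F(N)(g(z^0)),$$
where $\varepsilon>0$ and $g(z^0)\ne0$. They extend continuously to the union $\bar K$ of the Bohr compactifications of the $K_j$. By (6) and (7), applied to a tensor product of exponential polynomials, every finite sum of such functions has nonnegative supremum. The same therefore holds for every convex combination.

By the Hahn–Banach theorem, some Radon probability measure $\rho$ on $\bar K$ satisfies $\int u\,d\rho\ge0$ for all these $u$. As $F$ is symmetric, we may average $\rho$ over permutations. Letting $\varepsilon\to0$ gives (5) on $\bar K$.

Applying (5) to $1+\zeta a$, for scalar $a$ and small $\zeta\in\mathbb C$, shows that
$$\int e^{\langle\lambda,z\rangle}\,d\rho=e^{\langle\lambda,z^0\rangle}\qquad(\lambda\in\mathbb R^m).\tag{8}$$
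Let $\nu_0$ and $\nu_1$ be the parts of the distribution of one coordinate that lie on the compactified lines $\operatorname{Re}z=0$ and $\operatorname{Re}z=1$. By symmetry their masses are $1-s$ and $s$. Equation (8) and its complex conjugate give
$$\hat\nu_0(\lambda)+e^{\pm\lambda}\hat\nu_1(\lambda)=e^{\pm\lambda s}\qquad(\lambda\in\mathbb R).$$
These conditions determine $\nu_0$ and $\nu_1$, and $\omega_s$ satisfies them. So each coordinate has distribution $\omega_s$. In particular, $\rho$ is concentrated on $K$. ∎

Each coordinate is far from $0$ with probability of order $s$. The next lemma shows that two coordinates are rarely far from $0$ together.

**Lemma 3.3.** *For $i\neq j$ and $\delta>0$,*
$$\rho\bigl(|z_i|\ge\delta,\ |z_j|\ge\delta\bigr)\le18s^2/\delta^4.$$

*Proof.* The measure $\omega_s$ has moments of all orders. Differentiating (8) therefore gives $\int P\,d\rho=P(z^0)$ for every polynomial $P$.

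Choose signs $\epsilon_j$ and put $w=\sum\epsilon_jz_j$. On $K$ we have $w=\pm1+iy$, where $y=\sum\epsilon_jy_j$ and $y_j=\operatorname{Im}z_j$. Also $w(z^0)\in[-1,1]$. Taking real parts of $\int w^2\,d\rho$ and $\int w^4\,d\rho$ gives
$$1-\int y^2\,d\rho\ge0,\qquad1-6\int y^2\,d\rho+\int y^4\,d\rho\le1.$$
So $\int y^2\,d\rho\le1$ and $\int y^4\,d\rho\le6$. Averaging over signs,
$$\int\sum y_j^2\,d\rho\le1,\qquad\int\Bigl(\sum y_j^2\Bigr)^2d\rho\le6.$$
Since $\sum|z_j|^2=1+\sum y_j^2$, we obtain $\int(\sum|z_j|^2)^2\,d\rho\le9$. By symmetry,
$$\int|z_i|^2|z_j|^2\,d\rho\le\frac9{m(m-1)}\le18s^2,$$
and Markov's inequality applies. ∎

We recall Calderón's construction. For norms $N,A$ and $0<s<1$, the norm $(N\mathbin{\#_s}A)(v)$ is the infimum of
$$\sup_{y\in\mathbb R}\max\{N(f(iy)),\,A(f(1+iy))\}$$
over exponential polynomials $f$ in one variable with $f(s)=v$. (To pass from the usual definition to this one, periodize and take Fejér means; see [10].) Put $N\mathbin{\#_0}A=N$ and $N\mathbin{\#_1}A=A$. The duality, interpolation and reiteration theorems [4, Chapter 4] give:

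- **(C1)** $(N\mathbin{\#_s}A)^*=N^*\mathbin{\#_s}A^*$;
- **(C2)** $d(N\mathbin{\#_s}A,\,N'\mathbin{\#_s}A')\le(1-s)\,d(N,N')+s\,d(A,A')$;
- **(C3)** for $v\ne0$, the function $s\mapsto\log(N\mathbin{\#_s}A)(v)$ is convex and Lipschitz on $[0,1]$.

Call a norm $M$ **balanced** for $A_1,\dots,A_k$ if
$$\prod_{i=1}^k(M\mathbin{\#_s}A_i)(v)\ge M(v)^k,\qquad\prod_{i=1}^k(M^*\mathbin{\#_s}A_i^*)(\xi)\ge M^*(\xi)^k\tag{9}$$
for all $v$, $\xi$ and $s\in[0,1]$.

Put $R=\max_i d(A_i,A_1)$. By (C2), for $0<t<1$ the map
$$N\mapsto(\cdots((N\mathbin{\#_t}A_1)\mathbin{\#_t}A_2)\cdots)\mathbin{\#_t}A_k$$
is a strict contraction of the closed ball of radius $R$ about $A_1$. Let $M_t$ be its fixed point.

**Lemma 3.4.** *Every limit point of $M_t$ as $t\to0$ is balanced. In particular, a balanced norm exists.*

*Proof.* Put $N_0=M_t$ and $N_i=N_{i-1}\mathbin{\#_t}A_i$. Then $N_k=N_0$, and $d(N_i,N_0)\le2kRt$ for all $i$. For $v\neq 0$, the function
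$$s\mapsto\sum_i\log\frac{(N_{i-1}\mathbin{\#_s}A_i)(v)}{N_{i-1}(v)}$$
is convex and vanishes at $s=0$ and $s=t$. So it is nonnegative for $s\ge t$. Passing to the limit gives the first inequality in (9). The second follows in the same way, using (C1). ∎

We will compare $F(A)$ with a balanced norm at a vector where their ratio is largest. The norms need not be smooth or strictly convex there, so we first perturb one of them.

**Lemma 3.5.** *Let $N$ and $M$ be norms on $V$. There are invertible operators $T$, arbitrarily close to the identity, with the following property. Put $c=\max N(Tw)/M(w)$ and $L=c^{-1}N\circ T$, so that $L\le M$. Then there are $v\in V$, $\xi\in V^*$, a Euclidean norm $|\cdot|$ and a constant $C$ such that*
$$L(v)=M(v)=\xi(v)=M^*(\xi)=1,$$
*and for all $u\in\ker\xi$ and $\alpha\in\mathbb C$,*
$$L(v+u)\le1+C|u|^2,\tag{10}$$
$$M(\alpha v+u)\le1\implies|u|^2\le C(1-|\alpha|).\tag{11}$$

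*Proof.* Let $T$ maximize $\|T\|_{M\to N}-\kappa\|T-1\|_2^2$, where $\|\cdot\|_2$ is a Euclidean norm on operators. For large $\kappa$, the operator $T$ is close to $1$. Since $\|S\|_{M\to L}=c^{-1}\|TS\|_{M\to N}$, maximality gives
$$\|1+H\|_{M\to L}\le1+\ell(H)+C_1\|H\|_2^2$$
for all operators $H$, where $\ell$ is real-linear and $C_1>0$.

Choose $v$ with $L(v)=M(v)=1$, and $\xi$ with $L^*(\xi)=\xi(v)=1$. Then $M^*(\xi)=1$. Since $\|1+H\|_{M\to L}\ge1+\operatorname{Re}\xi(Hv)$, we must have $\ell(H)=\operatorname{Re}\xi(Hv)$. Choose $|\cdot|$ so that $v\perp\ker\xi$.

Taking $H=\xi(\cdot)u$ gives (10). For (11), take $H=\zeta\langle\cdot,u\rangle v$, so that $Hv=0$. If $M(\alpha v+u)\le1$ then
$$\bigl|\alpha+\zeta|u|^2\bigr|=|\xi((1+H)(\alpha v+u))|\le1+C_2|\zeta|^2|u|^2.$$
Choosing $\zeta$ with the argument of $\alpha$ and with modulus $1/(2C_2)$ gives $|u|^2\le4C_2(1-|\alpha|)$. ∎

**Proposition 3.6.** *If $F$ is a mean and $M$ is balanced for $A_1,\dots,A_k$, then $F(A_1,\dots,A_k)=M$.*

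*Proof.* Put $N=F(A)$. It suffices to prove that $N\le M$, since the same result for the dual list gives $N^*\le M^*$.

Let $c_0=\max N/M$ and $\varepsilon>0$. Apply Lemma 3.5, with $T$ so close to $1$ that $c\ge e^{-\varepsilon}c_0$ and $d(A_i\circ T,A_i)\le\varepsilon$ for all $i$. For $m>k$, put $s=1/m$ and
$$F_m=F(A_1,\dots,A_k,L,\dots,L),$$
where the list has $m$ entries. By (I), the mean of the norms $A_i\circ T$ is $N\circ T=cL$. By (III) and Lemma 3.1,
$$cL=F(A_1\circ T,\dots,A_k\circ T,cL,\dots,cL)\le e^{ks\varepsilon}c^{1-ks}F_m.$$
Evaluating at $v$ gives $c^{ks}\le e^{ks\varepsilon}F_m(v)$. We will prove that
$$F_m(v)\le1+o(s)\qquad(m\to\infty).\tag{12}$$
Then $c\le e^\varepsilon$, so $c_0\le e^{2\varepsilon}$, and the proposition follows.

Below, $C$ denotes constants independent of $s$ and of the parameters $\delta,\delta'$.

**Nearly extremal functions.** Put $\gamma_i(r)=\log(M^*\mathbin{\#_r}A_i^*)(\xi)$. These are convex Lipschitz functions with $\gamma_i(0)=0$, and $\sum\gamma_i\ge0$ by (9). By (C1), there are exponential polynomials $f_i$, depending on $s$, such that
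$$M(f_i(iy))\le1,\qquad A_i(f_i(1+iy))\le1,\qquad\xi(f_i(s))\ge e^{\gamma_i(s)-s^2}.$$
They are bounded on the strip, uniformly in $s$.

Write $f_i=\alpha_iv+u_i$, where $\alpha_i=\xi\circ f_i$. On the strip,
$$\log|\alpha_i(z)|\le\gamma_i(\operatorname{Re}z).$$
On the imaginary axis, $|\alpha_i|\le1$, and $|u_i|^2\le C(1-|\alpha_i|)$ by (11).

For $0<\delta<1$, put
$$I_\delta=\{iy:|y|\le\delta\},\qquad\eta(\delta)=\max_i\Bigl(\frac{\gamma_i(\delta)}\delta-\gamma_i'(0)\Bigr).$$
Then $\eta(\delta)\to0$ as $\delta\to0$. The complement of $I_\delta$ has $\omega_s$-measure at most $2s/\delta$.

Suppose that $s\le\delta/2$, and let $\omega_s^\delta$ be the harmonic measure at $s$ of the narrow strip $0\le\operatorname{Re}z\le\delta$. It gives mass $s/\delta$ to the right edge. Subharmonicity of $\log|\alpha_i|$ yields
$$\int_{i\mathbb R}-\log|\alpha_i|\,d\omega_s^\delta\le\frac s\delta\gamma_i(\delta)-\gamma_i(s)+s^2\le s(\eta(\delta)+s).$$
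On $I_\delta$, the density of $\omega_s^\delta$ is
$$\frac{\sin(\pi s/\delta)}{2\delta\,(\cosh(\pi y/\delta)-\cos(\pi s/\delta))}\ge\frac{s}{C(s^2+y^2)},$$
while that of $\omega_s$ is at most $s/(\pi(s^2+y^2))$. Hence
$$\int_{I_\delta}(1-|\alpha_i|)\,d\omega_s\le Cs(\eta(\delta)+s).\tag{13}$$
By the Cauchy–Schwarz inequality,
$$|u_i(s)|\le\int|u_i|\,d\omega_s\le C\sqrt{s(\eta(\delta)+s)}+Cs/\delta.$$
Since $\delta$ is arbitrary and $\alpha_i(s)\to1$, the vector $b=\sum_iu_i(s)/\alpha_i(s)$ satisfies $|b|^2=o(s)$.

**The test function.** Define
$$g(z)=\prod_{i=1}^k\alpha_i(z_i)\cdot\Bigl(v-b+\sum_{i=1}^k\frac{u_i(z_i)}{\alpha_i(z_i)}\Bigr).$$
The denominators cancel, so $g$ is an exponential polynomial on $\mathbb C^m$. It is bounded on $K$, uniformly in $s$. Moreover, $g(z^0)=\prod_i\alpha_i(s)\,v$ and $\prod_i\alpha_i(s)\ge e^{-ks^2}$.

Let $G(z)$ be the norm of $g(z)$ with respect to the $j(z)$th entry of the list defining $F_m$. By (5) and the concavity of the logarithm,
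$$F_m(v)\le e^{ks^2}\int G\,d\rho.\tag{14}$$
Fix $0<\delta'<\delta$, and put
$$\beta_\delta(z)=\sum_{i\le k}(1-|\alpha_i(z_i)|)\,1_{\{z_i\in I_\delta\}}.$$
By (13), $\int\beta_\delta\,d\rho\le Cs(\eta(\delta)+s)$ for small $s$, and similarly for $\delta'$. Divide $K$ into three regions.

1. *All of $z_1,\dots,z_k$ lie in $I_\delta$.* Then $j(z)>k$, so $G=L(g)$. Here
$$G\le1+C(\beta_\delta+|b|^2).$$
This follows from (10) when $\beta_\delta\le1/2$, and from the boundedness of $g$ otherwise.

2. *Some $z_i$ with $i\le k$ lies outside $I_\delta$, and the other $k-1$ lie in $I_{\delta'}$.* This region has measure at most $Cs/\delta$. Either $j(z)=i$ or $j(z)>k$. In both cases $f_i(z_i)$ has norm at most $1$, because $L\le M$. The difference between $g(z)$ and $\prod_{l\ne i}\alpha_l(z_l)\,f_i(z_i)$ has norm at most $C(|b|+\sum_{l\ne i}|u_l(z_l)|)$. So
$$G\le1+C\bigl(\sqrt{\beta_{\delta'}}+|b|\bigr).$$

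3. *The rest of $K$.* Here two coordinates have modulus at least $\delta'$. By Lemma 3.3, this region has measure at most $Cs^2/\delta'^4$. On it, $G\le C$.

Integrating, and using the Cauchy–Schwarz inequality on the second region, we obtain
$$\limsup_{s\to0}\frac1s\int(G-1)\,d\rho\le C\eta(\delta)+C\sqrt{\eta(\delta')/\delta}.$$
Let $\delta'\to0$ and then $\delta\to0$. Together with (14), this proves (12). ∎

*Proof of Theorems A and B.*

**Existence** was proved in Section 2.

**Uniqueness.** By Lemma 3.4 and Proposition 3.6, any two means agree. This proves Theorem A. From now on, $F$ denotes the mean.

Any integral restricts to a mean on uniform finite probability spaces. By invariance, it is therefore determined on families that take finitely many values, each with rational probability.

Let $N$ be any family and $\varepsilon>0$. Its values form a totally bounded set, of diameter at most $R$, say. Pull $N$ back to $X\times[0,1]$. Up to a remainder of measure at most $\varepsilon$, this space can be divided into finitely many pieces of rational measure, on each of which $N$ varies by at most $\varepsilon$. So there are families $N^-\le N\le N^+$ of the special kind above, with $N^+=e^{2\varepsilon}N^-$ on the pieces and $N^+=e^{2R}N^-$ on the remainder.

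By (I), every integral of $N$ lies between the integrals of $N^-$ and $N^+$. By Lemma 3.1, these are within distance $2\varepsilon(1+R)$ of each other. This proves Theorem B. ∎

**Corollary 3.7 (The Karcher equation for norms).** *The mean of $A_1,\dots,A_k$ is the unique balanced norm, and it is the limit of $M_t$ as $t\to0$.*

*Proof.* A mean exists, so Proposition 3.6 shows that all balanced norms are equal to it. Convergence follows from Lemma 3.4 and compactness. ∎

Thus the norms $M_t$, obtained by iterating Calderón's construction, play the role of Riemann sums. They depend on the order of the list, but their limit does not.

## 4. Examples and Banach spaces

**Examples 4.1.**

1. *The Lebesgue integral.* Let $u$ be a bounded measurable real function on a probability space $X$. By Theorem 2.3(a) and (b), the integral of the norms $e^{u(x)}|\cdot|$ on $\mathbb C$ is $e^{\int u}|\cdot|$.

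2. *Calderón's method.* Take a list of $m-l$ copies of $N$ and $l$ copies of $A$, with the copies of $A$ first. Applying (5) to $g(z)=f(z_1+\dots+z_l)$ shows that its mean is at most $N\mathbin{\#_{l/m}}A$. Duality gives equality. By approximation, a family equal to $A$ with probability $\theta$ and to $N$ otherwise has integral $N\mathbin{\#_\theta}A$. By (3) and Stafney's lemma [20, Lemma 2.5], this remains true on the intersection of any Banach couple.

3. *The Karcher mean.* Identify positive definite matrices $B$ with the norms $\langle Bv,v\rangle^{1/2}$. Then
$$B\mathbin{\#_s}B'=B^{1/2}(B^{-1/2}B'B^{-1/2})^sB^{1/2}.$$
The Karcher mean $B$ of $B_1,\dots,B_k$ solves $\sum_i\log(B^{-1/2}B_iB^{-1/2})=0$, and the inverse matrices solve the same equation. So the logarithms of the products in (9) have derivative zero at $s=0$. By (C3), $B$ is balanced, and hence it is the mean.

4. *The $L^p$ norms.* Let $p(x)\in[1,\infty]$ be measurable, and define $p$ by $1/p=\mathbb E(1/p(\mathbf x))$. On functions on a finite probability space, the integral of the $L^{p(x)}$ norms is the $L^p$ norm. Indeed, suppose that $p<\infty$ and $\|v\|_p=1$. For each $j$ with $v_j\ne0$, Lemma 2.1 provides $h_j\in\mathcal H$ with $|h_j|=|v_j|^{p/p(\mathbf x)}$ and $\mathbb Eh_j=|v_j|$. Substituting $(h_jv_j/|v_j|)_j$ into (2) gives one inequality, which is trivial when $p=\infty$. Duality gives the other. Conditional expectations extend the result to simple functions on $[0,1]$, so the completion of the integral is $L^p[0,1]$.

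Corollary 3.7 transfers properties of Calderón's method to the mean.

**Proposition 4.2 (Reiteration and Jensen's inequality).**

1. *If two lists have the same mean $M$, then their concatenation has mean $M$.*
2. *If $M=F(A_1,\dots,A_k)$, then $F(M\mathbin{\#_r}A_1,\dots,M\mathbin{\#_r}A_k)=M$ for all $r\in[0,1]$.*
3. *Let $\Phi$ be a continuous real function on the norms on $V$ such that $\Phi(N\mathbin{\#_s}A)$ is always convex in $s$. Then $\Phi(F(A_1,\dots,A_k))\le\frac1k\sum_i\Phi(A_i)$.*

*Proof.* The first two statements follow from (9) and the identity $M\mathbin{\#_s}(M\mathbin{\#_r}A)=M\mathbin{\#_{rs}}A$. For the third, use the notation of Lemma 3.4. Summing the inequalities $\Phi(N_i)\le(1-t)\Phi(N_{i-1})+t\Phi(A_i)$ gives $\sum\Phi(N_i)\le\sum\Phi(A_i)$. Let $t\to0$. ∎

For example, the volume of the unit ball of $N\mathbin{\#_s}A$ is log-concave in $s$ [9]. So the unit ball of a mean has volume at least the geometric mean of the volumes of the given unit balls.

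**Proposition 4.3 (No real mean).** *No symmetric rule on lists of three norms on finite-dimensional real vector spaces satisfies* (I) *and* (II).

*Proof.* Suppose that $F$ is such a rule. Lemma 3.1 holds with the same proof. On each $\mathbb R^n$, put $P=F(\ell^1,\ell^\infty,\ell^\infty)$, so that $P^*=F(\ell^\infty,\ell^1,\ell^1)$. A vector with $q$ entries equal to $\pm1$ and the rest zero has $P$-norm at most $q^{1/3}$ and $P^*$-norm at most $q^{2/3}$.

Let $0\ne v\in\mathbb R^2$. The entries of $v^{\otimes r}$ have at most $r+1$ absolute values. So some absolute value $a$, occurring $q$ times, satisfies $a^3q\ge\|v\|_3^{3r}/(r+1)$. Apply (I) to the tensor product, and pair $v^{\otimes r}$ with the signs of those $q$ entries:
$$P(v)^r\ge P(v^{\otimes r})\ge aq^{1/3}\ge(r+1)^{-1/3}\|v\|_3^r.$$
Hence $P\ge\|\cdot\|_3$ on $\mathbb R^2$. The same argument gives $P^*\ge\|\cdot\|_{3/2}$. By duality, both are equalities.

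The real map $(a,b)\mapsto(a+b,a-b)$ has norm $1$ from $\ell^1$ to $\ell^\infty$, and norm $2$ from $\ell^\infty$ to $\ell^1$. By Lemma 3.1, its norm from $\ell^3$ to $\ell^{3/2}$ is at most $2^{2/3}$. Evaluating at $(2,1)$ and cubing gives $(1+3\sqrt3)^2\le36$, which is false. ∎

**Remarks 4.4.**

1. Axiom (III) cannot be omitted. Start from $\#_{1/2}$, and define the mean of $k+1$ norms by repeatedly replacing each of them, simultaneously, by the mean of the other $k$. The diameter of the list shrinks by a factor of at least $k$ at each step, and the limit satisfies (I) and (II). On Hilbert norms it is the mean of [1], which differs from the Karcher mean [6].

2. Axiom (II) cannot be omitted. The largest norm below $\prod_iN_i^{1/m}$ satisfies (I) and (III), but does not send $(\ell^1,\ell^\infty)$ to $\ell^2$.

3. Axiom (III) cannot be strengthened to Fubini's theorem. Writing $\#$ for $\#_{1/2}$, that would imply $(A\#B)\#(C\#D)=(A\#C)\#(B\#D)$, which fails for matrices [1].

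Finally, we return to infinite dimensions. Given Banach spaces contractively included in a common Banach space, let $V$ consist of the vectors of uniformly bounded norm. Provided that the norms vary measurably, we define the integral of the Banach spaces to be the completion of $(V,\bar N)$.

An **extension** is a rule that assigns a norm to every family on every vector space, satisfies (I), and agrees with the integral in finite dimensions. Extensions form a category, with a map $Q\to Q'$ when the identity is a contraction from $Q(N)$ to $Q'(N)$ for every family $N$.

Call a family **approximable** if $V$ is separable for the norm $\sup_xN_x$ and there are finite-rank operators $P_n$, bounded uniformly in $n$ and $x$, such that
$$N_x(P_nv-v)\to0,\qquad\limsup_nN_x^*(\eta\circ P_n)\le N_x^*(\eta)$$
for all $x$, all $v$ and all functionals $\eta$. Examples include $L^p$ norms on dyadic step functions, translation-invariant norms on trigonometric polynomials, and Schatten norms on finitely supported matrices.

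For an approximable family, let $V'$ be the space of functionals $\eta$ with $\sup_xN_x^*(\eta)<\infty$. The norms $N_x^*$ form a family on $V'$, whose integral we write as $\overline{N^*}$.

**Theorem 4.5 (Universal property of the integral of Banach spaces).**

1. *Formula* (2) *defines the initial extension.*
2. *All extensions agree on approximable families.*
3. *For an approximable family, $\bar N^*(\xi)=\overline{N^*}(\xi)$ whenever $\xi\in V'$ and $N_x^*(\xi\circ P_n-\xi)\to0$ for every $x$.*

*Proof.* Formula (2) is an extension by Theorem 2.3. Let $Q$ be any extension. Axiom (I) for the inclusion of a finite-dimensional subspace $E$ gives $Q(N)\le\bar N^E$ on $E$. By (3), $Q(N)\le\bar N$. This proves the first statement.

Now let the family be approximable. Let $\xi$ be a functional with $c=\bar N^*(\xi)<\infty$, and take $G$ as in Theorem 2.3(b). By separability, we may realize $G$ as a random linear functional on $V$ with $N^*_{\mathbf x}(G)\le c$ almost surely.

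The coordinate functionals of $P_n$ lie in $V'$, because the $N_x$ are bounded below by a single norm. So $G\circ P_n\in\mathcal H\otimes V'$, and its expectation is $\xi\circ P_n$. The variables $N^*_{\mathbf x}(G\circ P_n)$ are uniformly bounded, with upper limit at most $c$. By Lemma 2.2 and Fatou's lemma,
$$\limsup_n\overline{N^*}(\xi\circ P_n)\le\bar N^*(\xi).\tag{15}$$

Axiom (I) for the pairing $V\times V'\to\mathbb C$, together with the first statement, gives
$$|\xi(P_nv)|\le Q(N)(v)\,Q(N^*)(\xi\circ P_n)\le Q(N)(v)\,\overline{N^*}(\xi\circ P_n).$$
Also $\bar N(P_nv-v)\le\mathbb EN_{\mathbf x}(P_nv-v)\to0$. So (15) gives $|\xi(v)|\le Q(N)(v)\,\bar N^*(\xi)$ for every such $\xi$. Hence $\bar N\le Q(N)$, proving the second statement.

In the third statement, $\overline{N^*}(\xi\circ P_n-\xi)\to0$ by Lemma 2.2 and dominated convergence. So (15) gives $\overline{N^*}(\xi)\le\bar N^*(\xi)$. The reverse inequality is (I) for the pairing. ∎

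In particular, consider any uniformly equivalent family of norms on a reflexive Banach space with a Schauder basis. The basis projections make it approximable, whatever their norms, and their adjoints converge strongly to the identity. For such families, then, the integral is uniquely determined and commutes isometrically with duality.
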